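\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmarginratio=1:1]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Magnetic eigenvalue counts on planar domains]{Exact and sharp eigenvalue counts for the magnetic Laplacian on planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

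\begin{abstract}
We prove an exact Weyl formula for the Dirichlet Laplacian with constant magnetic field $B\ge0$ on any rectifiable Jordan domain. At the Landau levels we obtain sharp bounds on all finitely connected domains. A smooth domain with flux $\phi$ and $h$ holes has at most $j(\phi+h)$ Dirichlet eigenvalues and at least $(j+1)(\phi-h)$ Neumann eigenvalues below $(2j+1)B$. In particular, the bound of Frank, Loss and Weidl for tiling domains holds for every simply connected domain. We show that it fails in the presence of holes. At zero field we prove P\'olya's inequalities up to errors controlled only by the number of holes, and we show that the Dirichlet inequality is false for Aharonov--Bohm operators with many poles.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{An exact Weyl formula with magnetic field}

Let $\Omega\subset\R^2=\C$ be a domain of finite measure, let $B\ge0$, and let $A\in C^\infty(\Omega;\R^2)$ have constant curl $b=\pm B$. We write $H_A^\Omega$ for the Dirichlet realization of $(-i\nabla-A)^2$ and $\lambda_1\le\lambda_2\le\dots$ for its eigenvalues. We call $\Omega$ \emph{smooth} if it is bounded with $C^\infty$ boundary. In that case we assume $A\in C^\infty(\overline\Omega)$ and denote the Neumann realization by $\tilde H_A^\Omega$ and its eigenvalues by $\mu_1\le\mu_2\le\dots$. The functions $N(\lambda,\cdot)$ and $N_<(\lambda,\cdot)$ count the eigenvalues $\le\lambda$ and $<\lambda$, respectively. Complex conjugation replaces $A$ by $-A$, so we may choose the sign of $b$. On a simply connected domain the spectrum depends only on $B$.

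For $A=0$, P\'olya's conjecture asserts that
\begin{equation}\label{eq:polya}
N(\lambda,H_0^\Omega)\le W\le N_<(\lambda,\tilde H_0^\Omega),\qquad W:=\frac{|\Omega|}{4\pi}\lambda .
\end{equation}
The first inequality was proved for tiling domains in \cite{Polya}, and both were proved for the disk in \cite{FLPS}. Baur \cite{B1} found that for the disk of radius $R$ the difference $W-N(\lambda,H_0^\Omega)$ is the sum of the fractional parts of the zeros of $\nu\mapsto J_\nu(R\sqrt\lambda)$. Tang and Wang \cite{TW1,TW2} proved \eqref{eq:polya} for bounded simply connected domains (Lipschitz in the Neumann case) by means of a unitary monodromy along the boundary. With this operator, Baur \cite{B2} extended his identity to rectifiable Jordan domains. Our first result extends it to every field strength.

Put $t_n=\sqrt{\lambda-(2n+1)b}$ and consider the weighted shift $(TU)_n=t_nU_{n+1}$ in one of two cases:
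\begin{enumerate}[label=(\Roman*)]
\item $b=-B$, $A=\frac b2(-x_2,x_1)$, $\lambda>0$ is arbitrary, and $T$ acts on $\ell^2(\N)$.
\item $b=B>0$, $\lambda=(2j+1)B$ is a Landau level, so that $t_j=0$, and $T$ acts on $\C^j=\ell^2(\{1,\dots,j\})$.
\end{enumerate}
The \emph{monodromy} of a closed curve $\gamma\colon[0,2\pi]\to\C$ is the unitary operator $V=Y(2\pi)$, where
\begin{equation}\label{eq:transport}
Y'=i\cA(\gamma')Y,\qquad Y(0)=I,\qquad \cA(\xi):=A\cdot\xi+\tfrac12(\bar\xi T+\xi T^*).
\end{equation}
Boundary curves are oriented with $\Omega$ on the left. If a unitary operator $V$ has eigenvalues $e^{2\pi i\theta_m}$ with $\theta_m\in[0,1)$, we call the $\theta_m$ its \emph{phases} and set $\vartheta(V)=\sum_m\theta_m\ge0$.

\begin{theorem}[Exact Weyl formula]\label{thm:weyl}
Let $\Omega$ be bounded by a rectifiable Jordan curve, let $B\ge0$ and $\lambda>0$, and let $V$ be the monodromy of $\partial\Omega$ in case \textup{(I)}. Then $V-I$ is trace class and
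\[
N(\lambda,H_A^\Omega)=\frac{|\Omega|}{4\pi}(\lambda+B)-\vartheta(V).
\]
\end{theorem}

For $B=0$ this is the theorem of \cite{B2}, which contains \cite[Theorem~1.1]{B1}.

\subsection{Sharp counts at the Landau levels}

Let $B>0$ and let $\phi=B|\Omega|/(2\pi)$ be the flux. At $\lambda=(2j+1)B$, Theorem~\ref{thm:weyl} gives $N\le(j+1)\phi$. Semiclassically one expects more, namely
\begin{equation}\label{eq:FLW}
N_<((2j+1)B,H_A^\Omega)\le j\phi,\qquad j\in\N_0 .
\end{equation}
This is the magnetic form of P\'olya's conjecture. Frank, Loss and Weidl \cite{FLW} proved it for tiling domains, and Frank \cite{Frank} treated the Neumann analogue. For the disk it follows from the identity of \cite[Theorem~1.3]{B1}. We know of no other non-tiling case in the literature.

We say that $\Omega$ has $h$ \emph{holes} if its complement in the Riemann sphere has $h+1$ components. The circulation of $A$ around the holes is arbitrary. For the Neumann problem we use, in case (II), the shift $\tilde T$ on $\ell^2(\{0,\dots,j\})$ with weights $\sqrt2\,t_0,t_1,\dots,t_{j-1}$.

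\begin{theorem}[Counts at the Landau levels]\label{thm:landau}
Let $\curl A=B>0$ and $j\in\N_0$. Let $\Omega$ be smooth with $h$ holes, and let $V_i$ and $\tilde V_i$, $0\le i\le h$, be the monodromies of its boundary curves in case \textup{(II)}, formed with $T$ and $\tilde T$. Then
\begin{align}
N((2j+1)B,H_A^\Omega)&\le j(\phi+h)-\sum_{i=0}^h\vartheta(V_i),\label{eq:D}\\
N_<((2j+1)B,\tilde H_A^\Omega)&\ge (j+1)(\phi-h)+\sum_{i=0}^h\vartheta(\tilde V_i^*).\label{eq:N}
\end{align}
For disks both are equalities. Moreover, every domain of finite measure with $h$ holes satisfies
\begin{equation}\label{eq:general}
N_<((2j+1)B,H_A^\Omega)\le j(\phi+h).
\end{equation}
\end{theorem}

For the disk, \eqref{eq:D} is the identity of \cite[Theorem~1.3]{B1}, and equality in \eqref{eq:N} proves \cite[Conjecture~6.4]{B1}. The case $j=0$ of \eqref{eq:N} is due to Fournais, Frank, Goffeng, Kachmar and Sundqvist \cite{FFGKS}.

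\begin{corollary}[Magnetic P\'olya inequalities]\label{cor:polya}
Every simply connected domain of finite measure satisfies \eqref{eq:FLW}. If it is smooth, then
\[
\mu_{n+1}\le\Bigl(2\Bigl\lceil\frac n\phi\Bigr\rceil-1\Bigr)B<\lambda_n,\qquad n\in\N .
\]
\end{corollary}

As $B\to0$ the middle term tends to $4\pi n/|\Omega|$. This gives a short new proof of the non-strict inequalities of \cite{TW1,TW2} on smooth domains. The consequence $\mu_{n+1}\le\lambda_n$ was known for convex domains \cite{Lot}.

\subsection{The role of the holes}

On multiply connected domains, \eqref{eq:polya} is known in special cases, such as annuli \cite{FLPSann,DS} and, for Dirichlet conditions, certain domains with very small holes \cite{TW1}. For arbitrary planar domains the best Dirichlet bound we know is $N\le\frac32W$, due to Speciel \cite{Sp}. We recover the sharp constant whenever the number of holes is small compared with $W$, uniformly in the geometry.

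\begin{theorem}[Zero field]\label{thm:zero}
Let $\Omega$ have finite measure and $h\ge1$ holes. If $\curl A=0$, then
\[
N(\lambda,H_A^\Omega)\le W+8h^{1/3}W^{2/3}.
\]
If $\Omega$ is smooth, then $N_<(\lambda,\tilde H_0^\Omega)\ge W-\frac52h^{1/2}W^{3/4}$.
\end{theorem}

In the Dirichlet bounds, the terms involving $h$ cannot simply be omitted.

\begin{theorem}[Counterexamples]\label{thm:counter}
In \textup{(i)} and \textup{(ii)} let $B>0$ and $A=\frac B2(-x_2,x_1)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $j\in\N$ there is a smooth domain which violates \eqref{eq:FLW}.
\item For every $h\in\N$ and $\varepsilon>0$ there is a smooth domain with $h$ holes and $N_<(3B,H_A^\Omega)>\phi+h-\varepsilon$. Thus \eqref{eq:general} is optimal for $j=1$.
\item There are a smooth domain $\Omega$, a potential with $\curl A=0$ and $n\in\N$ such that $\lambda_n<4\pi n/|\Omega|$.
\end{enumerate}
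\end{theorem}

Part (iii) contrasts with P\'olya's inequality for Aharonov--Bohm annuli \cite{Li}.

\subsection{Methods and open questions}

Equation \eqref{eq:transport} is a magnetic version of the transport of Tang and Wang \cite{TW1}, and the weight $\sqrt2$ appears in \cite{TW2}. The proof of Theorem~\ref{thm:weyl} follows the strategy of \cite{B2}, which builds on \cite{TW1}: the domain is grown from a point and then into a large disk.

Theorem~\ref{thm:landau} is proved differently. At a Landau level the transport is finite-dimensional, and it is the boundary operator of an elliptic first-order system in $\Omega$. We combine an index formula of Atiyah--Patodi--Singer type \cite{APS}, used for $j=0$ in \cite{FFGKS}, with an $L^2$-estimate in the manner of H\"ormander \cite{Hor}. No deformation of the domain is needed, which is why holes can be admitted.

We do not prove \eqref{eq:polya} for general multiply connected domains. By Theorem~\ref{thm:counter}\,(iii), a proof of the Dirichlet inequality has to use that there is no flux through the holes. We also do not know the optimal coefficient of $h$ in \eqref{eq:general} for $j\ge2$.

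\subsection{Organization of the paper and notation}

Section~\ref{sec:ladder} introduces the first-order system. Section~\ref{sec:landau} proves the inequalities of Theorem~\ref{thm:landau} and Corollary~\ref{cor:polya}, and Section~\ref{sec:disk} treats the disk. Theorem~\ref{thm:weyl} is proved in Section~\ref{sec:weyl}, and Theorems~\ref{thm:zero} and~\ref{thm:counter} in Section~\ref{sec:holes}. Inner products are linear in the second argument. The unit tangent $\tau$ and the outer normal $-i\tau$ are regarded as complex numbers.

\section{The ladder system and its boundary operator}\label{sec:ladder}

Let $\Pi=-i\nabla-A$, $a=\Pi_1+i\Pi_2$ and $a^\dagger=\Pi_1-i\Pi_2$. Then $a^\dagger a=\Pi^2-b$ and $aa^\dagger=\Pi^2+b$. On vector-valued functions put
\[
D_+=a-T,\qquad D_-=a^\dagger-T^* .
\]
Let $P$ be the projection onto the first basis vector $e_1$. Since $t_n^2-t_{n-1}^2=-2b$, in both cases (I) and (II) we have
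\begin{equation}\label{eq:comm}
[D_+,D_-]=2b+[T,T^*]=t_0^2P .
\end{equation}
Equivalently, the curvature $\partial_1\cA_2-\partial_2\cA_1-i[\cA_1,\cA_2]$ equals $\frac12t_0^2P$. Along a curve with arc length $s$ we consider
\[
\cT:=-i\partial_s-\cA(\tau)=\tfrac12(\bar\tau D_++\tau D_-).
\]
If $\Theta$ is a bounded self-adjoint operator with $e^{2\pi i\Theta}=V$, then $G(\varphi)=Y(\varphi)e^{-i\varphi\Theta}$ is unitary and periodic, and
\begin{equation}\label{eq:floquet}
G^*\bigl(-i\partial_\varphi-\cA(\gamma')\bigr)G=-i\partial_\varphi-\Theta .
\end{equation}

In case (I) with $B>0$ the operator $T$ is unbounded, and we interpret \eqref{eq:transport} by a change of frame. Let $T_0$ be the shift with weights $\sqrt{2Bn}$, so that $[T_0,T_0^*]=2B$. The Weyl operators $S(x)=\exp\bigl(\frac i2(\bar xT_0+xT_0^*)\bigr)$ satisfy
\[
\partial_\xi S=i\bigl(A\cdot\xi+\tfrac12(\bar\xi T_0+\xi T_0^*)\bigr)S .
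\]
The substitution $U\mapsto S^*U$ therefore replaces $\cA(\xi)$ by $\frac12S^*(\bar\xi K+\xi K^*)S$, where $K=T-T_0$. The weights of $K$ are $O(n^{-1/2})$, and the entries of $[K,T_0]$ and $[K,T_0^*]$ are $O(n^{-1})$. These operators are compact, so the new coefficient is bounded and of class $C^1$ in operator norm. Its curvature is $\frac12t_0^2S^*PS$. We call this the \emph{bounded frame}. For $B=0$ no change of frame is needed.

A \emph{separated solution} is a smooth solution of $\Pi^2u=\lambda u$ on $\R^2$ of the form $f(r)e^{il\varphi}$ with $l\in\Z$.

\begin{lemma}\label{lem:jets}
In case \textup{(I)}, let $u$ be a finite sum of separated solutions. Put $u_0=u$, $u_{n+1}=au_n/t_n$ and $U=(u_n)_{n\ge1}$. Then $u_n\to0$ faster than any exponential, locally uniformly, and along every smooth curve
\begin{equation}\label{eq:jets}
\cT U=\tfrac12t_0\,\tau u\,e_1 .
\end{equation}
\end{lemma}

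\begin{proof}
We have $\Pi^2u_n=(\lambda-2nb)u_n$ and hence $a^\dagger u_{n+1}=t_nu_n$. Thus $D_+U=0$ and $D_-U=t_0ue_1$, which gives \eqref{eq:jets}. For a single separated solution write $u_n=e^{br^2/4}g_n(r)e^{i(l+n)\varphi}$. With $m=l+n+1$, the relation $a^\dagger u_{n+1}=t_nu_n$ reads $(r^mg_{n+1})'=it_nr^mg_n$. For $m\ge1$ it follows that
\[
\sup_{[0,R]}|g_{n+1}|\le\frac{t_nR}{m+1}\sup_{[0,R]}|g_n| .
\]
Since $t_n=O(\sqrt n)$, the decay follows.
\end{proof}

\section{The count at the Landau levels}\label{sec:landau}

In this section we are in case (II), so that $t_0^2=2jB$. The domain $\Omega$ is smooth with boundary curves $\Gamma_0,\dots,\Gamma_h$. Put $\cB[U]=\int_{\partial\Omega}\langle U,\cT U\rangle\dd s$. This form is continuous on $H^1(\Omega)$ and does not depend on the parametrization of the boundary. We write $\tilde\cB$ and $\cB_0$ for the same form with $\tilde T$ and with $0$ in place of $T$.

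Green's formula reads
\begin{equation}\label{eq:green}
\langle a^\dagger f,g\rangle=\langle f,ag\rangle+\int_{\partial\Omega}\tau\bar fg\dd s .
\end{equation}
We apply it to $\|D_\pm U\|^2$ for smooth $U=(u_1,\dots,u_j)$ and use \eqref{eq:comm}. By density,
\begin{equation}\label{eq:energy}
\|D_-U\|^2=\|D_+U\|^2+t_0^2\|u_1\|^2+2\cB[U],\qquad U\in H^1(\Omega;\C^j).
\end{equation}
The same computation for scalar functions, together with $\|au\|^2+\|a^\dagger u\|^2=2\|\Pi u\|^2$, gives
\begin{equation}\label{eq:scalar}
\|\Pi u\|^2=\|au\|^2+B\|u\|^2+\cB_0[u],\qquad u\in H^1(\Omega).
\end{equation}

We will also use that
\begin{equation}\label{eq:uc}
u\in H_0^1(\Omega)\ \text{ and }\ au=0\quad\Longrightarrow\quad u=0 .
\end{equation}
Indeed, if $\psi\in C^\infty(\overline\Omega)$ solves $2\bar\partial\psi=i(A_1+iA_2)$, then $e^{-\psi}u$ is holomorphic and lies in $H_0^1(\Omega)$.

Let $\Omega_i$ be the component of the complement of $\Gamma_i$ in the sphere which contains $\Omega$. A Riemann map $F_i\colon\mathbb D\to\Omega_i$ is smooth up to the boundary \cite{Pom}, and we parametrize $\Gamma_i$ by $F_i(e^{i\varphi})$. Consider the transport for $T$ or for $\tilde T$, of rank $r=j$ or $r=j+1$. Choose $\Theta_i$ and $G_i$ as in \eqref{eq:floquet} and expand
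\[
G_i^*\,U|_{\Gamma_i}=\sum_{k\in\Z}c_{i,k}e^{ik\varphi},\qquad U\in H^1(\Omega;\C^r).
\]
By \eqref{eq:floquet}, the corresponding boundary form is
\begin{equation}\label{eq:diag}
2\pi\sum_{i,k}\langle c_{i,k},(k-\Theta_i)c_{i,k}\rangle .
\end{equation}
The shifts have trace zero. By Liouville's formula and Stokes' theorem, the winding numbers of the functions $\det G_i$ therefore add up to
\[
w=r\phi-\sum_i\tr\Theta_i .
\]
Let $H^{1/2}_\pm\subset H^{1/2}(\partial\mathbb D;\C^r)$ be the closed span of the Fourier modes with $\pm k\ge0$.

\begin{lemma}\label{lem:index}
For every bounded matrix function $E$ on $\Omega$, the operators
\[
L_+U=\bigl(\bar\partial U+EU,\ (c_{i,k})_{k\ge0}\bigr),\qquad
L_-U=\bigl(\partial U+EU,\ (c_{i,k})_{k\le0}\bigr)
\]
from $H^1(\Omega;\C^r)$ to $L^2(\Omega;\C^r)\oplus\bigoplus_iH^{1/2}_\pm$ are Fredholm, and $\operatorname{ind}L_\pm=\pm w-rh$.
\end{lemma}

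\begin{proof}
Complex conjugation reverses the winding numbers, so it suffices to treat $L_+$. The term $EU$ is compact and may be dropped. The map $\bar\partial\colon H^1\to L^2$ is onto, by the Cauchy transform. We thus need the index of the boundary map on $\mathcal O=\ker\bar\partial$.

Extend elements of $H^{1/2}_+$ holomorphically to $\mathbb D$ and consider
\[
\bigoplus_iH^{1/2}_+\to\mathcal O,\qquad (f_i)\mapsto\sum_if_i\circ F_i^{-1}.
\]
This map is onto by Cauchy's integral formula. If the sum vanishes, each summand extends holomorphically to the sphere and is constant. Hence the map has index $rh$.

Its composition with the boundary map is an operator matrix. The off-diagonal entries are smoothing, and the diagonal entries are the block Toeplitz operators with smooth symbols $G_i^*$. By the Gohberg--Krein theorem \cite{BS}, such an operator is Fredholm, and its index is minus the winding number of the determinant of its symbol. The composition therefore has index $w$, and the boundary map has index $w-rh$.
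\end{proof}

\begin{proof}[Proof of \eqref{eq:D}]
For $j=0$ the claim follows from \eqref{eq:scalar} and \eqref{eq:uc}. Let $j\ge1$, and choose the $\Theta_i$ with spectrum in $[0,1)$. Let $L_-U=(D_-U,(c_{i,k})_{k\le0})$. By Lemma~\ref{lem:index}, the right-hand side of \eqref{eq:D} equals $-\operatorname{ind}L_-$. Let $\mathcal E$ be the span of the Dirichlet eigenfunctions with eigenvalue at most $(2j+1)B$. We claim that
\begin{equation}\label{eq:claim}
u\in\mathcal E\ \text{ and }\ L_-U=(ue_1,0)\quad\Longrightarrow\quad U=0 .
\end{equation}
Then $L_-$ is injective, and its range meets $\mathcal Ee_1\oplus\{0\}$ only in $0$. Hence $\dim\mathcal E\le-\operatorname{ind}L_-$, which is \eqref{eq:D}.

To prove \eqref{eq:claim}, note that $\|au\|\le t_0\|u\|$ by \eqref{eq:scalar}. The first component of $D_-U=ue_1$ is $a^\dagger u_1=u$. Since $u\in H_0^1(\Omega)$,
\[
\|u\|^2=\langle u_1,au\rangle\le t_0\|u_1\|\,\|u\| .
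\]
Thus $\|D_-U\|=\|u\|\le t_0\|u_1\|$, and \eqref{eq:energy} gives $\|D_+U\|^2+2\cB[U]\le0$. Only modes with $k\ge1$ occur in \eqref{eq:diag}, and for these $k-\Theta_i>0$. It follows that $U\in H_0^1$ and $D_+U=0$. Now \eqref{eq:uc} gives $u_j=0$, then $u_{j-1}=0$, and so on.
\end{proof}

\begin{proof}[Proof of \eqref{eq:N}]
Choose the $\Theta_i$ for $\tilde T$ with spectrum in $(-1,0]$. Let $\mathcal K$ be the space of all $\tilde U=(u_0,\sqrt2u_1,\dots,\sqrt2u_j)\in H^1$ such that
\[
au_n=t_nu_{n+1}\quad(0\le n<j),\qquad au_j=0,\qquad c_{i,k}=0\quad(k\ge0).
\]
This is the kernel of an operator of the form $L_+$. By Lemma~\ref{lem:index}, $\dim\mathcal K$ is at least the right-hand side of \eqref{eq:N}. The map $\tilde U\mapsto u_0$ is injective on $\mathcal K$. By \eqref{eq:uc} and \eqref{eq:diag}, $\tilde\cB[\tilde U]<0$ for $0\ne\tilde U\in\mathcal K$. By the variational principle it remains to show that
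\begin{equation}\label{eq:neumann}
\|\Pi u_0\|^2-(2j+1)B\|u_0\|^2\le\tilde\cB[\tilde U].
\end{equation}
For $j=0$ this is \eqref{eq:scalar}. For $j\ge1$ put $U=(u_1,\dots,u_j)$. Since $D_+U=0$, \eqref{eq:energy} gives $\|a^\dagger u_1\|^2\le t_0^2\|u_1\|^2+2\cB[U]$. Together with \eqref{eq:green} and $au_0=t_0u_1$, this yields
\[
0\le\|a^\dagger u_1-t_0u_0\|^2\le t_0^2\bigl(\|u_0\|^2-\|u_1\|^2\bigr)+2\cB[U]-2t_0\re\int_{\partial\Omega}\tau\bar u_1u_0\dd s .
\]
By \eqref{eq:scalar}, the left-hand side of \eqref{eq:neumann} equals $t_0^2(\|u_1\|^2-\|u_0\|^2)+\cB_0[u_0]$. It is therefore at most
\[
\cB_0[u_0]+2\cB[U]-2t_0\re\int_{\partial\Omega}\tau\bar u_1u_0\dd s=\tilde\cB[\tilde U].\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{eq:general}]
Let $\Omega$ now be any domain of finite measure with $h$ holes, and let $n=N_<((2j+1)B,H_A^\Omega)$. There is an $n$-dimensional subspace of $C_c^\infty(\Omega)$ on which the Rayleigh quotient is less than $(2j+1)B$. Choose a smooth domain $\Omega'\Subset\Omega$ containing the supports, and fill in all holes of $\Omega'$ which lie in $\Omega$. Each remaining hole contains a hole of $\Omega$. Now apply \eqref{eq:D} to $\Omega'$.
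\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polya}]
The first claim is \eqref{eq:general} with $h=0$. Let $j=\lceil n/\phi\rceil-1$, so that $j\phi<n\le(j+1)\phi$. Then \eqref{eq:D} gives $\lambda_n>(2j+1)B$. For every field $B'>B$, \eqref{eq:N} gives more than $n$ Neumann eigenvalues below $(2j+1)B'$. Let $B'\searrow B$.
\end{proof}

\section{The disk}\label{sec:disk}

Let $\Omega=D_R$ be the disk of radius $R$ about $0$, with $A=\frac b2(-x_2,x_1)$. Let $\mathsf N=\operatorname{diag}(n)$ and $Z(\varphi)=e^{i(\varphi+\pi/2)\mathsf N}$. Along $\gamma=Re^{i\varphi}$,
\begin{equation}\label{eq:jacobi}
Z^*\bigl(-i\partial_\varphi-\cA(\gamma')\bigr)Z=-i\partial_\varphi-J_R,\qquad J_R:=\frac{bR^2}2-\mathsf N+\frac R2(T+T^*).
\end{equation}
The monodromy is thus unitarily equivalent to $e^{2\pi iJ_R}$. The same holds for $\tilde T$, with a Jacobi matrix $\tilde J_R$.

The following lemma adapts the Jacobi operator argument of \cite[Remark~4.5]{B1}.

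\begin{lemma}\label{lem:disk}
In case \textup{(I)}, $\ \frac14t_0^2R^2-\vartheta(e^{2\pi iJ_R})\le N(\lambda,H_A^{D_R})$.
\end{lemma}

\begin{proof}
The operator $J_r$ is self-adjoint on the domain of $\mathsf N$ and has compact resolvent. Its eigenvalues $\nu_1(r)>\nu_2(r)>\dots$ are simple and analytic in $r$, with $\nu_m(0)=-m$. For $r>0$ a normalized eigenvector $v$ has $v_1\ne0$, and it lies in the domain of every power of $\mathsf N$. The expectation in $v$ of
\[
[J_r,T-T^*]=T+T^*-r[T,T^*]
\]
vanishes. By \eqref{eq:comm},
\[
\nu_m'(r)=br+\tfrac12\langle v,(T+T^*)v\rangle=\tfrac12t_0^2r|v_1|^2>0 .
\]
Summing over $m$ with Parseval's identity and integrating, we get $\sum_m(\nu_m(R)+m)=\frac14t_0^2R^2$. The left-hand side of the lemma is therefore $\sum_m\lfloor\nu_m(R)+m\rfloor$. This is the number of pairs $(l,r)\in\Z\times(0,R]$ such that $l$ is an eigenvalue of $J_r$.

For such a pair let $f_l(r)e^{il\varphi}$ be a non-zero separated solution. By \eqref{eq:jets} and \eqref{eq:jacobi}, there is a rapidly decaying vector $c$ with $(l-J_r)c=\frac12rt_0f_l(r)e_1$. Pairing with the eigenvector gives $f_l(r)=0$. By Sturm's oscillation theorem, the number of zeros of all the $f_l$ in $(0,R]$ is $N(\lambda,H_A^{D_R})$.
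\end{proof}

We turn to case (II). Let $L_j^{(\alpha)}$ be the Laguerre polynomial and, as in \cite{B1}, put
\[
Q_j(\beta,z)=2z\,\partial_zL_j^{(\beta)}(z)+(\beta-z)L_j^{(\beta)}(z).
\]

\begin{proposition}\label{prop:disk}
For $\Omega=D_R$, equality holds in \eqref{eq:D} and \eqref{eq:N}. The zeros $\beta_1>\dots>\beta_{j+1}$ of $Q_j(\cdot,\phi)$ are real and simple, they satisfy $\beta_m>-m$, and
\[
N_<((2j+1)B,\tilde H_A^{D_R})=\sum_{m=1}^{j+1}\bigl(\lceil\beta_m\rceil+m-1\bigr)=(j+1)\phi+\sum_{m=1}^{j+1}\{-\beta_m\}.
\]
\end{proposition}

\begin{proof}
The lower right $k\times k$ minors of $\alpha-J_R$ satisfy
\[
p_k=(\alpha+j-k+1-\phi)p_{k-1}-(k-1)\phi\,p_{k-2}.
\]
This recurrence has the generating function $\sum_k p_ks^k/k!=(1+s)^{\alpha+j}e^{-\phi s}$, so $p_k=k!\,L_k^{(\alpha+j-k)}(\phi)$. Using $\partial_zL_j^{(\beta)}=-L_{j-1}^{(\beta+1)}$ we obtain
\[
\det(\alpha-J_R)=j!\,L_j^{(\alpha)}(\phi),\qquad\det(\beta-\tilde J_R)=j!\,Q_j(\beta,\phi).
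\]
Let $\alpha_1>\dots>\alpha_j$ be the eigenvalues of $J_R$. By \cite[Theorem~1.3 and Lemma~2.3]{B1} we have $N((2j+1)B,H_A^{D_R})=j\phi-\sum_m\{\alpha_m\}$, which is equality in \eqref{eq:D}. The same lemma shows that $\alpha_m>-m$ and that $L_j^{(l)}$ has $\#\{m:-m<l\le\alpha_m\}$ zeros in $(0,\phi]$.

The $\beta_m$ are the eigenvalues of $\tilde J_R$, so $\beta_1>\alpha_1>\beta_2>\dots>\alpha_j>\beta_{j+1}$. For real $l$, the quotient $q(l)=Q_j(l,\phi)/L_j^{(l)}(\phi)$ is therefore negative exactly on the intervals $(\alpha_m,\beta_m)$ and $(-\infty,\beta_{j+1})$. Since $(-1)^jL_j^{(-j-1)}(z)=\sum_{i\le j}z^i/i!$, we find
\[
(-1)^jQ_j(-j-1,\phi)=\sum_{i\le j}(i-j-1)\frac{\phi^i}{i!}-\frac{\phi^{j+1}}{j!}<0 .
\]
Hence $q(-j-1)<0$, which forces $\beta_{j+1}>-j-1$. Thus $\beta_m>-m$ for all $m$.

Put $\zeta=Br^2/2$. For angular momentum $l\ge-j$ the regular radial solution is $f=\zeta^{l/2}e^{-\zeta/2}L_j^{(l)}(\zeta)$, and $Rf'(R)/f(R)=q(l)$. By oscillation theory, the number of Neumann eigenvalues below $(2j+1)B$ in this channel is the number of zeros of $f$ in $(0,R]$, plus one if $q(l)<0$. This number is $\#\{m\le j+1:-m<l<\beta_m\}$.

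For $l<-j$ the regular solution is $f=\zeta^{|l|/2}e^{-\zeta/2}\sum_kd_k\zeta^k$ with
\[
d_0=1,\qquad\frac{d_k}{d_{k-1}}=\frac{|l|-j+k-1}{k(|l|+k)}\ge\frac1{|l|+k}.
\]
Hence $f>0$ and $f'>0$, and these channels contribute nothing. Summing over $l$ gives the first identity. The second follows from $\sum_m\beta_m=\tr\tilde J_R=(j+1)\phi-\frac12j(j+1)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:landau}.

\section{The exact Weyl formula}\label{sec:weyl}

In this section we are in case (I), so that $t_0^2=\lambda+B$. We use the following abstract result.

\begin{lemma}[{\cite[Lemma~3.3 and Proposition~3.4]{B2}}]\label{lem:path}
Let $X_\sigma$, $\sigma\in[\sigma_0,\sigma_1]$, be a norm-continuous path of unitary operators such that $X_{\sigma_0}-I$ is trace class. Suppose that $\partial_\sigma X_\sigma=iQ_\sigma X_\sigma$ on $(\sigma_0,\sigma_1]$, where $Q_\sigma\ge0$ is continuous in trace norm and $\int\tr Q_\sigma\dd\sigma<\infty$. Then every $X_\sigma-I$ is trace class, and the following holds.
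\begin{enumerate}[label=\textup{(\roman*)}]
\item If $X_{\sigma_0}=I$, then $\vartheta(X_\sigma)<\infty$ for all $\sigma$.
\item If $\vartheta(X_\sigma)<\infty$ for all $\sigma$, then
\[
\frac1{2\pi}\int_{\sigma_0}^\sigma\tr Q-\vartheta(X_\sigma)+\vartheta(X_{\sigma_0})
\]
is an integer-valued, non-decreasing and right-continuous function of $\sigma$. If $\beta\in(0,1)$ exceeds all phases of $X_{\sigma_*}$, then for $\sigma<\sigma_*$ close to $\sigma_*$ its increment from $\sigma$ to $\sigma_*$ is the number of phases of $X_\sigma$ above $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
We work in the bounded frame and write
\[
M(\Omega)=\frac{t_0^2|\Omega|}{4\pi}-\vartheta(V),\qquad N(\Omega)=N(\lambda,H_A^\Omega).
\]

\emph{Step 1: Growing domains.} Let $\gamma_\sigma(\varphi)$ be a smooth family of curves bounding domains $\Omega_\sigma$, with Jacobian $\mathcal J=\partial_\sigma\gamma\times\partial_\varphi\gamma\ge0$. Let $F=\frac12t_0^2S^*PS$ be the curvature. Differentiating \eqref{eq:transport} gives
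\[
\partial_\varphi\bigl(Y^*\partial_\sigma Y-iY^*\cA(\partial_\sigma\gamma)Y\bigr)=i\mathcal J\,Y^*FY .
\]
Let $R_\sigma$ be the transport along $\sigma\mapsto\gamma_\sigma(0)$, and put $X_\sigma=R_\sigma^*V_\sigma R_\sigma$. Integrating over $\varphi$, we obtain $\partial_\sigma X_\sigma=iQ_\sigma X_\sigma$ with
\[
Q_\sigma=R_\sigma^*V_\sigma\Bigl(\int_0^{2\pi}\mathcal J\,Y^*FY\dd\varphi\Bigr)V_\sigma^*R_\sigma\ge0,\qquad\tr Q_\sigma=\frac{t_0^2}2\,\partial_\sigma|\Omega_\sigma| .
\]
Every smooth Jordan domain is reached from a point by the images of concentric circles under a Riemann map. By Lemma~\ref{lem:path}, $V-I$ is trace class, $\vartheta(V)<\infty$ and $M\ge0$ for all such domains. Part (ii) of that lemma therefore applies to $\sigma\mapsto M(\Omega_\sigma)$.

\emph{Step 2: $M-N$ does not decrease if $\mathcal J>0$.} The eigenvalues depend continuously on $\sigma$. So $N(\Omega_\sigma)$ is non-decreasing and right-continuous, and its jump at $\sigma_*$ is at most the multiplicity $m$ of $\lambda$ in $\Omega_{\sigma_*}$. We show that $M$ jumps by at least $m$.

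Let $\sigma=\sigma_*-\varepsilon$ and let $u$ lie in the eigenspace. Denote by $u'$ its normal derivative on $\partial\Omega_{\sigma_*}$ and by $\kappa>0$ the normal velocity. At corresponding points of $\partial\Omega_\sigma$,
\[
u=-\varepsilon\kappa u'+O(\varepsilon^2),\qquad au=-\tau u'+O(\varepsilon).
\]
By unique continuation, $u'\not\equiv0$ unless $u=0$. Hence there is a constant $C$ such that, for small $\varepsilon$ and all $u\ne0$ in the eigenspace,
\begin{equation}\label{eq:link}
\frac{t_0^2}4\int_{\partial\Omega_\sigma}|u|^2\dd s<\frac{C\varepsilon}2\re\int_{\partial\Omega_\sigma}\tau u\,\overline{au}\dd s .
\end{equation}
By the Lax--Malgrange theorem \cite{Mal}, solutions of $\Pi^2u=\lambda u$ on the simply connected domain $\Omega_{\sigma_*}$ are limits in $C^1(\overline{\Omega_\sigma})$ of solutions on $\R^2$. These in turn are limits of the partial sums of their angular Fourier series. Thus \eqref{eq:link} also holds on an $m$-dimensional space of finite sums of separated solutions.

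By \eqref{eq:jets}, on this space \eqref{eq:link} reads $\|\cT U\|^2<C\varepsilon\langle U,\cT U\rangle$ in $L^2(\partial\Omega_\sigma)$. So the spectral subspace of $\cT$ for $(0,C\varepsilon)$ has dimension at least $m$. By \eqref{eq:floquet}, the eigenvalues of $\cT$ are $2\pi(k-\theta)/|\partial\Omega_\sigma|$, where $k\in\Z$ and $\theta$ is a phase of $V_\sigma$. At least $m$ phases therefore lie in an interval $(1-C'\varepsilon,1)$, and Lemma~\ref{lem:path}\,(ii) gives the claim.

\emph{Step 3: Smooth domains.} Growing $\Omega$ from a point gives $M(\Omega)-N(\Omega)\ge0$. We continue to grow it along the level curves of the exterior Riemann map until it is star-shaped about $0$, and then radially into a disk $D_R$. By Step~2 and Lemma~\ref{lem:disk},
\[
0\le M(\Omega)-N(\Omega)\le M(D_R)-N(D_R)\le0 .
\]

\emph{Step 4: Rectifiable boundaries.} Let $\Psi$ be the exterior Riemann map and $\gamma_\sigma(\varphi)=\Psi(\sigma e^{i\varphi})$ for $1\le\sigma\le2$. Since $\partial\Omega$ is rectifiable, $\Psi'$ lies in the Hardy class $H^1$ \cite{Pom}. Hence, as $\sigma\searrow1$, we have $\gamma_\sigma\to\gamma_1$ uniformly and $\gamma_\sigma'\to\gamma_1'$ in $L^1$. Also, $\sigma\mapsto\gamma_\sigma(0)$ has finite length. So $X_\sigma$ is norm-continuous up to $\sigma=1$.

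As $\tr Q_\sigma$ is integrable, $X_1-I$ is trace class. Moreover $\vartheta(X_1)\le\liminf_{\sigma\searrow1}\vartheta(X_\sigma)<\infty$. Lemma~\ref{lem:path}\,(ii) now gives $M(\Omega_\sigma)=M(\Omega)$ for $\sigma$ close to $1$.

The exterior of $\Omega$ is connected and hence not thin at any point of $\partial\Omega$. Functions in $H^1(\R^2)$ which vanish on it therefore belong to $H_0^1(\Omega)$, see \cite{AH}. It follows that $\lambda_n(\Omega_\sigma)\nearrow\lambda_n(\Omega)$, so that $N(\Omega_\sigma)=N(\Omega)$ for $\sigma$ close to $1$. Step~3 completes the proof.
\end{proof}

\section{Domains with holes}\label{sec:holes}

\subsection{Zero field}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
\emph{Dirichlet case.} For every open $\omega\subset\Omega$, the diamagnetic inequality gives
\begin{equation}\label{eq:heat}
N(\lambda,H_A^\omega)\le e\tr e^{-H_A^\omega/\lambda}\le e\,\frac{|\omega|}{4\pi}\lambda .
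\end{equation}
We may thus assume that $\eta:=(h/W)^{1/3}\le\frac14$.

Put $L=\sqrt{|\Omega|/h}$ and $\delta=(\eta\lambda)^{-1/2}$. Let $\Sigma$ consist of the horizontal lines $x_2\in y+L\Z$ and of $h$ vertical segments of length $L$, each joining two adjacent lines and passing through a point of one of the holes. Let $\Sigma_\delta$ be its $\delta$-neighbourhood. Averaging over $y$, we can arrange that
\[
|\Omega\cap\Sigma_\delta|\le\frac{2\delta|\Omega|}L+2\delta hL=\frac2{\sqrt\pi}\,\eta\,|\Omega| .
\]
The complement of $\Omega\setminus\Sigma$ in the sphere is connected, so all components of $\Omega\setminus\Sigma$ are simply connected. On them $A$ can be gauged away, and P\'olya's inequality holds by \cite{TW1}, or by Corollary~\ref{cor:polya}, and exhaustion.

Let $\rho=\frac\pi2\min\{\operatorname{dist}(\cdot,\Sigma)/\delta,1\}$. We apply the IMS localization formula with the cut-offs $\sin\rho$ and $\cos\rho$. With $\lambda'=\lambda+\pi^2/(4\delta^2)$ and \eqref{eq:heat}, it gives
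\begin{align*}
N(\lambda,H_A^\Omega)&\le N(\lambda',H_A^{\Omega\setminus\Sigma})+N(\lambda',H_A^{\Omega\cap\Sigma_\delta})\\
&\le W\Bigl(1+\frac{\pi^2}4\eta\Bigr)\Bigl(1+\frac{2e}{\sqrt\pi}\eta\Bigr)\le W(1+8\eta).
\end{align*}

\emph{Neumann case.} We may assume that $W^{1/4}>\frac52\sqrt h$. Choose $B$ such that $\phi=h^{1/2}W^{1/4}$. Then $h<\phi<\frac25\sqrt W$. Let $\nabla^\perp=(-\partial_2,\partial_1)$ and
\[
A(x)=\frac B{2\pi}\nabla^\perp\int_\Omega\log|x-y|\dd y .
\]
The Ahlfors--Beurling inequality $\bigl|\int_\Omega(x-y)^{-1}\dd y\bigr|\le\sqrt{\pi|\Omega|}$, see \cite{AB}, gives $|A|\le\frac\phi2\sqrt{4\pi/|\Omega|}$.

We have $\|\nabla u\|\le\|\Pi u\|+\|A\|_\infty\|u\|$ and $(2j+1)B=\frac{4\pi}{|\Omega|}(j+\frac12)\phi$. Therefore \eqref{eq:N} implies $N_<(\lambda,\tilde H_0^\Omega)\ge(j+1)(\phi-h)$ whenever
\[
(j+\tfrac12)\phi\le\bigl(\sqrt W-\tfrac\phi2\bigr)^2 .
\]
This condition holds for $j=0$. The largest admissible $j$ satisfies $(j+1)\phi\ge W-\frac32\phi\sqrt W$. Hence
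\[
N_<(\lambda,\tilde H_0^\Omega)\ge W-\tfrac32\phi\sqrt W-\frac h\phi W=W-\tfrac52h^{1/2}W^{3/4}.\qedhere
\]
\end{proof}

\subsection{Counterexamples}

By scaling we take $B=1$. Let $A_0=\frac12(-x_2,x_1)$, and let $\Pi$ and $a^\dagger$ refer to $A_0$. Let $\cL_m\subset L^2(\R^2)$ be the eigenspace of $\Pi^2$ with eigenvalue $2m+1$. Let $\cL_m^n\subset\cL_m$ be the span of the functions $(a^\dagger)^m(x^le^{-|x|^2/4})$ with $0\le l<n$. The mean of a periodic function $f$ is denoted by $\langle f\rangle$.

\begin{lemma}\label{lem:LL}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $0<\ell\le1$ and let $f$ be bounded and $\ell\Z^2$-periodic. Then for $u\in\cL_m$ and $v\in\cL_{m'}$,
\[
\bigl|\langle u,fv\rangle-\langle f\rangle\langle u,v\rangle\bigr|\le C_{m,m'}\,\ell^8\langle|f|\rangle\|u\|\|v\| .
\]
\item For $\varepsilon>0$ and $u\in\cL_m^n$ we have $\int_{|x|^2>2(1+\varepsilon)n}|u|^2\le C_{m,\varepsilon}\,n^{-1}\|u\|^2$.
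\end{enumerate}
\end{lemma}

\begin{proof}
(i) Split $x$ into the guiding centre, which commutes with $\Pi$, and a linear function of $\Pi$. Then $e^{iq\cdot x}$ is a unitary operator preserving each $\cL_m$, times a Weyl operator in $\Pi$. Its block between $\cL_{m'}$ and $\cL_m$ therefore has norm at most $C(1+|q|)^{m+m'}e^{-|q|^2/4}$. Sum over the non-zero frequencies $q\in\frac{2\pi}\ell\Z^2$ of the Fej\'er means of $f$ and pass to the limit.

(ii) The spanning functions have different angular momenta, so it suffices to treat each of them. For the $l$-th one, $|x|^2/2$ has mean $l+m+1$ and variance $2lm+l+m+1$, by the three-term recurrence for Laguerre polynomials. Apply Chebyshev's inequality.
\end{proof}

Given $\varepsilon>0$, let $\Delta_n$ be the disk of radius $\sqrt{2(1+\varepsilon)n}+2$ about $0$. Let $\eta_n\in C_c^\infty(\Delta_n;[0,1])$ equal $1$ for $|x|^2\le2(1+\varepsilon)n$, with $|\nabla\eta_n|\le1$. In the proofs of (i) and (iii), the domains we construct can afterwards be replaced by smooth subdomains, as in the proof of \eqref{eq:general}.

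\begin{proof}[Proof of Theorem~\ref{thm:counter}\,(i)]
Let $\chi$ be a $\Z^2$-periodic logarithmic cut-off which vanishes near the closed disks of radius $\delta$ about $\Z^2$, such that $\langle|\nabla\chi|^2+(1-\chi)^2\rangle\to0$ as $\delta\to0$. By Lemma~\ref{lem:LL}\,(i), $\|u\nabla\chi\|+\|(1-\chi)u\|=o(1)\|u\|$ uniformly for $u\in\bigoplus_{m<j}\cL_m$. On this space $\|\Pi u\|^2\le(2j-1)\|u\|^2$.

Fix a small $\delta$, and then $\varepsilon$ with $(1+\varepsilon)(1-\pi\delta^2)<1$. By Lemma~\ref{lem:LL}\,(ii), for large $n$ the functions $\eta_n\chi u$ with $u\in\bigoplus_{m<j}\cL_m^n$ form a space of dimension $jn$ on which the Rayleigh quotient is below $2j+1$. They are supported in $\Delta_n$ with the small disks removed. The flux of this set is $(1+\varepsilon)(1-\pi\delta^2)n+o(n)$, which is less than $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}\,(ii)]
Put $\zeta=|x|^2/2$ and consider the annulus $1-\delta<\zeta<n+\delta$ with $0<\delta<1$. Its flux is $\phi=n-1+2\delta$. At energy $3$ and angular momentum $l\ge0$, one radial solution is $f_l=\zeta^{l/2}e^{-\zeta/2}(l+1-\zeta)$. The solution which vanishes on the inner boundary is $f_lI_l$, where
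\[
I_l(\zeta)=\int_{1-\delta}^\zeta\frac{g_l(s)\dd s}{(s-l-1)^2},\qquad g_l(s)=e^ss^{-l-1}.
\]
The integral is a Hadamard finite part. There is no residue, because $g_l$ has its minimum at $l+1$.

On $(l+1,\infty)$ the function $I_l$ increases from $-\infty$ to $\infty$, so it has a zero $\zeta_l$. Keeping only the contributions of $[1,2]$ and of $|s-l-1|\le\delta$, we find for large $l$ that
\[
I_l(l+1+\delta)\ge\frac1{2^{l+1}l^2}-\frac2\delta\Bigl(\frac e{l+1}\Bigr)^{l+1}>0 .
\]
For large $n$ we thus have $\zeta_l<n+\delta$ for all $0\le l<n$. Each of these channels has an eigenvalue below $3$, so $N_<(3,H_{A_0}^\Omega)\ge n=\phi+1-2\delta$. Finally, join $h$ translates of the annulus by thin tubes and take $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}\,(iii)]
The idea is that a fine lattice of weak poles acts like the operator $\Pi^2+1$, whose lowest level attains P\'olya's bound. A homogenization corrector then lowers this level.

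Let $g$ be the $\Z^2$-periodic solution of $\Delta g=2\pi(\sum_{p\in\Z^2}\delta_p-1)$ with $\langle g\rangle=0$. It is bounded above, and $\langle g\cos2\pi x_1\rangle=-\frac1{2\pi}$. For small $\alpha>0$ put
\[
\ell=\sqrt{2\pi\alpha},\qquad\psi(x)=\alpha g(x/\ell),\qquad A=A_0+\nabla^\perp\psi,\qquad\rho=e^{2\psi}.
\]
Then $\curl A=0$ outside $\ell\Z^2$, and each lattice point is an Aharonov--Bohm pole of flux $\alpha$.

For $v\in C_c^\infty(\R^2)$, the function $e^\psi v$ behaves like $r^\alpha$ at the poles. It therefore lies in the form closure of $C_c^\infty(\R^2\setminus\ell\Z^2)$. The Aharonov--Casher conjugation \cite{AC} turns $e^\psi a^\dagger e^{-\psi}$ into the operator $a^\dagger$ for the potential $A$. Since $\curl A=0$,
\begin{equation}\label{eq:AC}
\|(-i\nabla-A)(e^\psi v)\|^2=\int\rho\,|a^\dagger v|^2 .
\end{equation}

Put
\[
\kappa=\frac{\langle\rho\cos(2\pi x_1/\ell)\rangle}{\langle\rho\rangle}=-\frac\alpha\pi+O(\alpha^2),\qquad\chi(x_1)=\frac{\kappa\ell}{2\pi}\sin\frac{2\pi x_1}\ell .
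\]
Then $\langle\rho(1-\chi')^2\rangle\le(1-\kappa^2)\langle\rho\rangle$, $\langle\rho\chi^2\rangle=O(\alpha^3)$ and $\langle\rho\rangle=1+O(\alpha^2)$.

For $u_0\in\cL_0$ let $u_1=a^\dagger u_0\in\cL_1$ and $u_2=a^\dagger u_1\in\cL_2$, so that $\|u_1\|^2=2\|u_0\|^2$ and $\|u_2\|^2=8\|u_0\|^2$. We take
\[
v=u_0-i\chi u_1,\qquad\text{so that}\qquad a^\dagger v=(1-\chi')u_1-i\chi u_2 .
\]
Different Landau levels are orthogonal. Lemma~\ref{lem:LL}\,(i) therefore gives, uniformly in $u_0$,
\begin{align*}
\int\rho|a^\dagger v|^2&\le\bigl(2(1-\kappa^2)\langle\rho\rangle+O(\alpha^3)\bigr)\|u_0\|^2,\\
\int\rho|v|^2&\ge\bigl(\langle\rho\rangle-O(\alpha^3)\bigr)\|u_0\|^2 .
\end{align*}
Fix $\alpha$ so small that the quotient is at most some $E<2$, and fix $\varepsilon$ with $(1+\varepsilon)E<2$.

On $\Omega=\Delta_n\setminus\ell\Z^2$ we use the trial functions $e^\psi\eta_nv$ with $u_0\in\cL_0^n$. Since $\rho$ and $\chi$ are bounded, \eqref{eq:AC} and Lemma~\ref{lem:LL}\,(ii) give $\lambda_n\le E+o(1)$ as $n\to\infty$. As $|\Omega|=2\pi(1+\varepsilon)n+o(n)$, we obtain $\lambda_n|\Omega|<4\pi n$ for large $n$.
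\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} D.~R. Adams and L.~I. Hedberg, \emph{Function Spaces and Potential Theory}, Springer, 1996.
\bibitem{AC} Y. Aharonov and A. Casher, Ground state of a spin-1/2 charged particle in a two-dimensional magnetic field, Phys. Rev. A 19 (1979).
\bibitem{AB} L. Ahlfors and A. Beurling, Conformal invariants and function-theoretic null-sets, Acta Math. 83 (1950).
\bibitem{APS} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, Spectral asymmetry and Riemannian geometry I, Math. Proc. Cambridge Philos. Soc. 77 (1975).
\bibitem{B1} M. Baur, Exact eigenvalue counts for the disk, arXiv:2611.38739.
\bibitem{B2} M. Baur, Exact Weyl formula for rectifiable Jordan domains, arXiv:2612.01944.
\bibitem{BS} A. B\"ottcher and B. Silbermann, \emph{Analysis of Toeplitz Operators}, 2nd ed., Springer, 2006.
\bibitem{DS} G. Dai and Y. Sun, P\'olya's conjecture for Neumann eigenvalues of annuli, arXiv:2610.05146.
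\bibitem{FLPS} N. Filonov, M. Levitin, I. Polterovich and D.~A. Sher, P\'olya's conjecture for Euclidean balls, Invent. Math. 234 (2023).
\bibitem{FLPSann} N. Filonov, M. Levitin, I. Polterovich and D.~A. Sher, P\'olya's conjecture for Dirichlet eigenvalues of annuli, J. London Math. Soc. 113 (2026).
\bibitem{FFGKS} S. Fournais, R.~L. Frank, M. Goffeng, A. Kachmar and M. Sundqvist, Counting negative eigenvalues for the magnetic Pauli operator, Duke Math. J.; arXiv:2307.16079.
\bibitem{Frank} R.~L. Frank, Remarks on eigenvalue estimates and semigroup domination, arXiv:0903.0561.
\bibitem{FLW} R.~L. Frank, M. Loss and T. Weidl, P\'olya's conjecture in the presence of a constant magnetic field, J. Eur. Math. Soc. 11 (2009).
\bibitem{Hor} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, Acta Math. 113 (1965).
\bibitem{Li} Y. Li, P\'olya's conjecture for Dirichlet eigenvalues of spherical shells and Aharonov--Bohm annuli, arXiv:2610.27707.
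\bibitem{Lot} V. Lotoreichik, Inequalities between Dirichlet and Neumann eigenvalues of the magnetic Laplacian, arXiv:2405.12077.
\bibitem{Mal} B. Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution, Ann. Inst. Fourier 6 (1956).
\bibitem{Polya} G. P\'olya, On the eigenvalues of vibrating membranes, Proc. London Math. Soc. (3) 11 (1961).
\bibitem{Pom} Ch. Pommerenke, \emph{Boundary Behaviour of Conformal Maps}, Springer, 1992.
\bibitem{Sp} R. Speciel, Planar Dirichlet eigenvalue bounds from a trace identity, arXiv:2610.05636.
\bibitem{TW1} Q. Tang and Z. Wang, Strict Dirichlet P\'olya inequality for simply connected planar domains, arXiv:2610.13139.
\bibitem{TW2} Q. Tang and Z. Wang, Strict Neumann P\'olya inequality for simply connected planar Lipschitz domains, arXiv:2612.14211.
\end{thebibliography}

\end{document}
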